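\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\p{\partial}
\def\eps{\varepsilon}
\def\CK{\mathbb{L}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Closed extensions of vacuum initial data]{Closed extensions of vacuum initial data sets with arbitrary ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complete vacuum initial data set without Killing initial data, each of whose ends is weakly expanding or weakly contracting, is a smooth limit on compact sets of vacuum initial data sets on closed manifolds. Nothing else is assumed about the ends. For constant mean curvature data in dimensions $3\le n\le 7$, we prove a version which allows symmetries and preserves the mean curvature. It includes the maximal case. If there are no local symmetries near infinity, every compact subset embeds isometrically in a closed vacuum initial data set. As corollaries, we obtain a corresponding statement for spacetimes and an approximation of maximal data by asymptotically flat maximal data.
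\end{abstract}

\maketitle

\section{Introduction}

A bounded region of a globally hyperbolic vacuum spacetime is determined by a compact piece of its initial data. The extension problem for the constraint equations asks which compact pieces occur inside the global solutions that one usually studies, namely closed or asymptotically flat ones. Chru\'sciel and Delay (\cite{CD} Section 8.6) constructed extensions under smallness assumptions. Czimek \cite{Cz} extended small maximal data on a ball to asymptotically flat maximal data. Chru\'sciel and Cong (\cite{CC} Theorem 6.4) extended arbitrary vacuum data a short distance beyond the boundary. The gluing theorems of Corvino and Schoen \cite{CS} and of Chru\'sciel, Isenberg and Pollack \cite{CIP} allow large data, but they modify an asymptotically flat end or a neighbourhood of a point, and do not remove a general end.

\medskip

In cosmology, this is the question of whether a finite region can reveal that space is infinite. Near the standard model, Ringstr\"om \cite{R} showed that observations are compatible with every closed spatial topology. For general data there are obstructions coming from the positive mass theorem. For example, an annulus in the Schwarzschild slice of negative mass lies in no closed vacuum initial data set (Remark \ref{rk:neg}). That slice, however, is incomplete.

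\medskip

For positive scalar curvature, Gromov's non-compact domination conjecture (\cite{G} Section 4.7) predicts that complete manifolds are no more flexible than closed ones. In this direction Chen \cite{Ch}, adapting a method of Wang and Zhu, recently showed that a complete orientable manifold of positive scalar curvature and dimension $3\le n\le 7$ is exhausted by domains which carry positive scalar curvature metrics with minimal boundary.

\medskip

We study the corresponding question for the vacuum Einstein equations: is completeness enough to guarantee a closed extension? Here the geometry of the given piece has to be kept, there is a momentum constraint, and the extension has to solve equations. Throughout, we fix a cosmological constant $\Lambda\in\R$. The terminology, including Killing initial data (KIDs), is recalled in Section \ref{prelim}.

\begin{thm}\label{main}
Let $(M^n,g,k)$, $n\ge3$, be a complete vacuum initial data set. Assume that
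\begin{enumerate}
\item $(M,g,k)$ has no KIDs, and
\item there is a compact set $K_0$ such that on each component of $M\setminus K_0$, either $\tr_gk\ge0$ or $\tr_gk\le0$.
\end{enumerate}
Then $(M,g,k)$ is a limit of closed vacuum initial data sets.
\end{thm}

There may be infinitely many ends, and no bound on curvature, injectivity radius or $k$ is required. The proof closes the ends by making the mean curvature very large. The next theorem does not change the mean curvature, and it allows KIDs.

\begin{thm}\label{cmc}
Let $(M^n,g,k)$, $3\le n\le7$, be a complete vacuum initial data set with constant mean curvature $\tr_gk=\tau$, where $2\Lambda\le\frac{n-1}{n}\tau^2$. If equality holds, assume that $k\not\equiv\frac{\tau}{n}g$. Then $(M,g,k)$ is a limit of closed vacuum initial data sets with the same constant mean curvature $\tau$.
\end{thm}

For $\Lambda=0$, this covers all complete constant mean curvature vacuum data with $k\not\equiv0$ in these dimensions. Among them are the homogeneous ones, whether or not they have compact quotients.

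Both proofs first produce closed data containing matter away from the given piece. The following theorem replaces this matter by gravitational waves of high frequency. The principle is that of Burnett \cite{B}, and Touati \cite{T1,T2} carried it out for small null dust data on $\R^3$. We need a version for large data on closed manifolds.

\begin{thm}[Density theorem, cf. \cite{T1,T2}]\label{density}
Let $(X^n,g,k)$, $n\ge3$, be a closed initial data set with
$$(\mu,J)=\eta^2(\bar\mu,\bar J),$$
where $\eta,\bar\mu,\bar J$ are smooth, $\eta\not\equiv0$, and $\bar\mu>|\bar J|_g$ on $X$. Then there are smooth vacuum data $(g_j,k_j)$ on $X$ such that
\begin{enumerate}
\item $\tr_{g_j}k_j=\tr_gk$,
\item $g_j\to g$ uniformly on $X$, and
\item $(g_j,k_j)\to(g,k)$ smoothly on compact subsets of the interior of $\{\eta=0\}$.
\end{enumerate}
\end{thm}

In the absence of local symmetries, the approximation can be made exact.

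\begin{cor}\label{exact}
Let $(M,g,k)$ be as in Theorem \ref{main}, and suppose that it has no local KIDs near infinity. Then every compact subset of $M$ has a neighbourhood which embeds, preserving $g$ and $k$, in a closed vacuum initial data set. Every compact subset of the maximal globally hyperbolic development has a neighbourhood which embeds isometrically in a vacuum spacetime with a closed Cauchy surface.
\end{cor}

For maximal data, we also obtain asymptotically flat approximations with no smallness assumption.

\begin{cor}\label{AF}
Let $\Lambda=0$. Every complete maximal vacuum initial data set $(M^3,g,k)$ with $k\not\equiv0$ is a limit of complete maximal vacuum initial data sets with a single end, which is asymptotically flat.
\end{cor}

\begin{rem}\label{rk:neg}
Some form of completeness is necessary for closed extensions. Let $n=3$ and $\Lambda=0$, and suppose that an annulus of the negative mass Schwarzschild slice lies in a closed vacuum initial data set. In the universal cover, a lift of the middle sphere separates. Keep the side of smaller radii and attach the Schwarzschild end. The result is complete and spin and has negative energy, contradicting the positive mass theorem with arbitrary ends \cite{CLZ}.
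\end{rem}

\begin{rem}
We do not settle the case of an end on which $\tr_gk$ changes sign arbitrarily far out. The restriction $n\le7$ in Theorem \ref{cmc} is used only for the regularity of $\mu$-bubbles. For the genericity of the absence of KIDs, see \cite{BCS}.
\end{rem}

Section \ref{prelim} contains the definitions and the results that we quote. Theorem \ref{main} is proved in Section \ref{shield}. In Section \ref{prep}, we remove the trace-free part of $k$ near infinity, and in Section \ref{close} we prove Theorem \ref{cmc}. The corollaries are proved in Section \ref{embed}, and Theorem \ref{density} in Appendix \ref{app}.

\section{Preliminaries}\label{prelim}

Initial data sets are smooth and connected, and closed means compact without boundary. In the proofs of the results on complete data we assume that $M$ is non-compact, since closed data approximate themselves.

\begin{defn}
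An \emph{initial data set} $(M,g,k)$ consists of a Riemannian manifold and a symmetric $(0,2)$-tensor. Its energy and current densities are
$$\mu=\tfrac12\left(R_g+(\tr_gk)^2-|k|_g^2\right)-\Lambda,\qquad J=\dv_g\left(k-(\tr_gk)g\right).$$
It is \emph{vacuum} if $\mu=0$ and $J=0$, and \emph{maximal} if $\tr_gk=0$. It satisfies the \emph{strict dominant energy condition} (strict DEC) if $\mu>|J|_g$.
\end{defn}

\begin{defn}
We say that $(M,g,k)$ is a \emph{limit} of initial data sets of a given class if, for every compact $K\subset M$, there are $(X_j,g_j,k_j)$ in that class and embeddings of a fixed neighbourhood of $K$ into $X_j$ under which the pullbacks of $(g_j,k_j)$ converge smoothly to $(g,k)$.
\end{defn}

\begin{defn}
A \emph{KID} of vacuum data on an open set is a non-zero element of the kernel of the formal adjoint of the linearisation of $(g,k)\mapsto(\mu,J)$. The data have \emph{no local KIDs near infinity} if there is a compact set outside which no open set carries a KID.
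\end{defn}

On a connected open set this kernel is finite dimensional, and a KID cannot vanish on an open subset (\cite{CH} Section 2.3). Along an exhaustion by connected domains, the restriction maps between the kernels are therefore eventually isomorphisms. Hence if $M$ has no KIDs, neither do the large domains of the exhaustion.

We use the local deformation theorem of Corvino--Schoen \cite{CS} and Chru\'sciel--Delay \cite{CD} in the following form. See \cite{CH} for the uniformity near a given data set.

\begin{thm}[\cite{CS,CD,CH}]\label{local}
Let $\overline A$ be a compact connected manifold with boundary, with vacuum data $(g,k)$ having no KIDs in its interior $A$. Let $(g_j,k_j)\to(g,k)$ and $\varphi_j\to0$ in $C^\infty(\overline A)$. Suppose that $\mu(g_j,k_j)-\varphi_j$ and $J(g_j,k_j)$ are supported in a fixed compact subset of $A$. Then for large $j$ there are smooth data $(g'_j,k'_j)$ with $(\mu,J)=(\varphi_j,0)$, which agree with $(g_j,k_j)$ to infinite order at $\p A$ and converge to $(g,k)$ in $C^\infty_{loc}(A)$.
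\end{thm}

We need two ways of changing the data. If $h$ is a function, then $(g,\hat k)$ with $\hat k=k+\frac{h}{n-1}g$ has
\begin{equation}\label{shift}
\hat\mu=\mu+h\tr_gk+\frac{n}{2(n-1)}h^2,\qquad\hat J=J-dh.
\end{equation}
For the second, write $\tau=\tr_gk$ and $\sigma=k-\frac\tau ng$, and set
$$s=2\Lambda-\frac{n-1}{n}\tau^2,\quad a=\frac{4(n-1)}{n-2},\quad p=\frac{n+2}{n-2},\quad\kappa=\min\{1,p-1\}.$$
Thus $2\mu=R_g-|\sigma|^2-s$ and $J=\dv\sigma-\frac{n-1}{n}d\tau$. Given a metric $\gamma$, a $\gamma$-trace-free tensor $\omega$ and a function $u>0$, the data with \emph{seed} $(\gamma,\omega)$ and \emph{factor} $u$ are
$$\tilde g=u^{\frac4{n-2}}\gamma,\qquad\tilde k=u^{-2}\omega+\frac\tau n\tilde g.$$
They have mean curvature $\tau$, and
\begin{equation}\label{conf}
\begin{split}
2u^p\tilde\mu&=-a\Delta_\gamma u+R_\gamma u-|\omega|_\gamma^2u^{-p-2}-su^p,\\
u^{p+1}\tilde J&=\dv_\gamma\omega-\tfrac{n-1}{n}u^{p+1}d\tau.
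\end{split}
\end{equation}
If $\tau$ is constant, $s\le0$ and the seed is $(g,\sigma)$, this gives
\begin{equation}\label{confcmc}
\begin{split}
2u^p\tilde\mu&=-a\Delta u+2\mu u+|\sigma|^2(u-u^{-p-2})+|s|(u^p-u),\\
u^p|\tilde J|_{\tilde g}&=u^{-\frac n{n-2}}|J|_g.
\end{split}
\end{equation}

The mean curvature $H$ of a boundary is taken with respect to the outward normal $\nu$, so that it is positive for Euclidean balls. We recall two results on it. Orientability plays no role in their proofs.

\begin{thm}[\cite{Z} Proposition 2.1, \cite{CL} Proposition 12]\label{bubble}
Let $B$ be a compact Riemannian manifold of dimension at most $7$ with $\p B=\p_-B\sqcup\p_+B$. Let $\hat h$ be smooth in the interior and tend to $\pm\infty$ at $\p_\pm B$. Fix a smooth region $E_0$ which contains a collar of $\p_-B$ and misses a collar of $\p_+B$. Among the sets $E$ of finite perimeter which agree with $E_0$ near $\p B$, the functional
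$$\operatorname{Per}(E)+\int_B(\mathbf 1_E-\mathbf 1_{E_0})\,\hat h$$
has a minimiser. Its boundary in the interior of $B$ is smooth, with $H=-\hat h$.
\end{thm}

\begin{thm}[\cite{BH} Sections 3 and 4]\label{double}
Let $(\Omega,g)$ be compact, with $R_g>s$ for a constant $s$ and $H>0$ on $\p\Omega$. Then $g$ can be changed in an arbitrarily small neighbourhood of $\p\Omega$ to a metric with $R>s$ whose double is smooth.
\end{thm}

\section{Shielding for expanding and contracting ends}\label{shield}

Tsang (\cite{Ts} Section 4) combined \eqref{shift} with the shielding functions of \cite{LUY,LLU} to create a trapped boundary when $\tr_gk$ has a sign. We use the same deformation, and stop at a value of $|h|$ so large that it dominates an arbitrary extension of the data.

\begin{proof}[Proof of Theorem \ref{main}]
Let $K$ be compact. We may assume that it contains a neighbourhood of $K_0$. There is then a smooth function $\varsigma$ on $M$ with $\varsigma=\pm1$ and $\varsigma\tau\ge0$ on $M\setminus K$. Take a bounded smooth connected domain $U\supset K$ without KIDs, and a smooth function $\eta$ which vanishes near $K$, with $1-\eta\in C_c^\infty(U)$. By completeness, there is a smooth proper function $\rho\ge0$ on $M$ with $|\nabla\rho|\le1$ and $\rho=0$ on $\overline U$.

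Let $\eps>0$. Choose a compact connected smooth domain $\Omega$ whose interior contains $\{\rho\le5/\eps\}$. In a collar of $\p\Omega$ disjoint from this set, change $(g,k)$ so that near $\p\Omega$ the metric is a product and $k=0$. Then choose $L>\eps$ so large that the changed data satisfy
\begin{equation}\label{large}
\tfrac12L^2>L|\tau|+|\mu|+|J|\quad\text{on }\Omega.
\end{equation}
Let $f$ be smooth, with $f(0)=1/\eps$, $-\frac14\le f'\le0$, and $f=1/L$ on $[5/\eps,\infty)$. Set
$$h=\frac{\varsigma}{f(\rho)},\qquad\hat k=k+\frac h{n-1}g.$$
On the collar, $h=\pm L$ is locally constant, so $\hat\mu>|\hat J|$ by \eqref{shift} and \eqref{large}. On the rest of $\Omega\setminus K$, the data $(g,k)$ are vacuum, $h\tau\ge0$ and $|dh|\le\frac14h^2$. Hence $\hat\mu-|\hat J|\ge\frac14h^2>0$ there.

On $\overline U$ we have $h=\eps\varsigma$. Thus $(g,\hat k)\to(g,k)$ in $C^\infty(\overline U)$ as $\eps\to0$, and $\hat J|_U$ is supported in $K$. Apply Theorem \ref{local} on $U$ with $\varphi=\eta^2\hat\mu$, along a sequence $\eps\to0$. We obtain smooth data on $\Omega$ which equal $(g,\hat k)$ outside $U$, converge to $(g,k)$ in $C^\infty_{loc}(U)$, and have densities $\eta^2(\hat\mu,\hat J)$.

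The inequality $\hat\mu>|\hat J|$ on $\Omega\setminus K$ also holds for the new metric, because $\hat J=0$ on $U\setminus K$. Since $\eta$ vanishes near $K$, the densities can be written as $\eta^2(\bar\mu,\bar J)$ with $\bar\mu>|\bar J|$ on all of $\Omega$. Near $\p\Omega$, the metric is a product and $\hat k=\pm\frac L{n-1}g$, so the data extend by reflection to the double of $\Omega$. Theorem \ref{density} and a diagonal argument complete the proof.
\end{proof}

\begin{rem}
If $\tr_gk\ge0$ on all of $M\setminus K_0$, we can take $\varsigma=1$ and replace the double by any closed manifold $X$ containing $\Omega$. Extend $(g,k)$ arbitrarily to $X$, impose \eqref{large} on $X$, and let $h=L$ outside $\Omega$. In particular, if $M$ is diffeomorphic to $\R^n$, the approximating data can be placed on any prescribed closed $n$-manifold.
\end{rem}

\section{Preparation of initial data sets with umbilic ends}\label{prep}

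In this section, $(M,g,k)$ is as in Theorem \ref{cmc}. Thus $s\le0$ is constant, $\dv\sigma=0$, $R_g=|\sigma|^2+s$, and
$$c:=|\sigma|^2+|s|\not\equiv0.$$
Multiplying $\sigma$ by a cut-off function $\chi$ creates the current $\sigma(\nabla\chi,\cdot)$. We pay for it by a conformal change, which has to be small on a given compact set. The required cut-off functions are logarithms of Green potentials, as in the theory of optimal Hardy weights \cite{DFP}.

\begin{prop}\label{cutoff}
Let $\mathcal L=-a\Delta+\kappa c$. There are $\chi_j\in C_c^\infty(M)$ with $0\le\chi_j\le1$, and smooth functions $v_j>0$, such that
\begin{enumerate}
\item on each compact set, $\chi_j=1$ for large $j$,
\item $\mathcal Lv_j>|\nabla\chi_j|^2$ on $M$, and
\item $v_j\to0$ in $C^\infty_{loc}(M)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal H$ be the completion of $C_c^\infty(M)$ with respect to $\int a|\nabla\phi|^2+\kappa c\phi^2$. As $c>0$ on some ball, the Poincar\'e inequality embeds $\mathcal H$ in $H^1_{loc}(M)$. So for $f\in C_c^\infty(M)$ there is a unique weak solution $\mathcal Gf\in\mathcal H$ of $\mathcal L\mathcal Gf=f$. It is smooth, and it is positive if $0\le f\not\equiv0$. The operator $\mathcal G$ is symmetric.

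Fix such an $f$ with $\int f=1$ and let $G=\mathcal Gf$. Let $G_i$ solve $\mathcal LG_i=f$ with zero boundary values on the domains of a smooth exhaustion, and extend $G_i$ by zero. These functions are orthogonal projections of $G$, so $G_i\to G$ in $\mathcal H$, and hence locally uniformly. By the maximum principle,
$$0\le G_i\le G\le\max_{\supp f}G.$$

Choose a smooth $\vartheta:\R\to[0,1]$ with $\vartheta=0$ on $(-\infty,-2]$, $\vartheta=1$ on $[-1,\infty)$ and $|\vartheta'|\le2$. For $L\ge1$, let $\chi=\vartheta(L^{-1}\log G_i)\in C_c^\infty(M)$. Then
$$|\nabla\chi|^2=F(G_i)|\nabla G_i|^2,\qquad F(t)=\frac{\vartheta'(L^{-1}\log t)^2}{L^2t^2}.$$
The function $F$ is bounded and supported in $[e^{-2L},e^{-L}]$, and
$$\Theta(t):=\int_0^tyF(y)\,dy\le\frac4L.$$
Testing $\mathcal LG_i=f$ with $\Theta(G_i)$ gives
$$a\int G_iF(G_i)|\nabla G_i|^2\le\frac4L.$$
For fixed $L$, the functions $(G-G_i)F(G_i)$ are uniformly bounded and tend to $0$ pointwise, while $|\nabla G_i|^2$ converges in $L^1$. Since $a>4$, it follows that $\int G|\nabla\chi|^2\le1/L$ for large $i$. Also $\chi=1$ on $\{G_i\ge e^{-L}\}$. Letting $L\to\infty$ and choosing $i$ large depending on $L$, we get functions $\chi_j$ which satisfy (1) and $\int G|\nabla\chi_j|^2\to0$.

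Let $w_j=\mathcal G(|\nabla\chi_j|^2)\ge0$. By symmetry, $\int fw_j\to0$. On each bounded domain, $\mathcal Lw_j=0$ for large $j$. The Harnack inequality and interior estimates give $w_j\to0$ in $C^\infty_{loc}$. Finally, let $\{f_l\}$ be a locally finite partition of unity with compact supports. Choose $\eps_l>0$ so small that $v_0=\sum\eps_l\mathcal Gf_l$ converges in $C^\infty_{loc}$. Then $v_0>0$ and $\mathcal Lv_0>0$, and we take $v_j=w_j+v_0/j$.
\end{proof}

\begin{prop}\label{umbilic}
There are complete data $(g_j,k_j)$ on $M$ with mean curvature $\tau$ such that
\begin{enumerate}
\item the strict DEC holds on $M$,
\item $k_j=\frac\tau ng_j$ outside a compact set depending on $j$,
\item $(g_j,k_j)\to(g,k)$ in $C^\infty_{loc}(M)$, and
\item on each compact set, $J(g_j,k_j)=0$ for large $j$.
\end{enumerate}
\end{prop}

\begin{proof}
For $\eps>0$, take the seed $(g,\chi_j\sigma)$ and the factor $u=1+\eps+\frac{v_j}{\kappa\eps}$. Since $u\ge1$, the new metric is complete, and
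$$u-\chi_j^2u^{-p-2}\ge u-1,\qquad u^p-u\ge(p-1)(u-1).$$
Therefore \eqref{conf} gives
\begin{align*}
2u^p(\tilde\mu-|\tilde J|_{\tilde g})&\ge-a\Delta u+\kappa c(u-1)-2|\sigma||\nabla\chi_j|\\
&>\frac{|\nabla\chi_j|^2}{\kappa\eps}+\kappa\eps|\sigma|^2-2|\sigma||\nabla\chi_j|\ge0.
\end{align*}
The current vanishes in the interior of $\{\chi_j=1\}$. Now let $\eps\to0$, choosing $j$ large depending on $\eps$.
\end{proof}

\section{Closing the ends with constant mean curvature}\label{close}

The next proposition uses the idea of Wang--Zhu and Chen (see \cite{Ch} Section 2) that the minimising property of a $\mu$-bubble controls the boundary term of the conformal Laplacian. We need in addition a conformal factor which is at least $1$ everywhere and equal to $1$ on the given compact set.

\begin{prop}\label{closing}
Let $(M^n,g,k)$, $3\le n\le7$, be complete and satisfy the strict DEC. Suppose that $\tau$ is constant, $s\le0$, and $\sigma$ has compact support. Then every compact $K\subset M$ has a neighbourhood which embeds, preserving $g$ and $k$, in a closed initial data set with mean curvature $\tau$ satisfying the strict DEC.
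\end{prop}

\begin{proof}
We may assume that $K$ is connected and contains $\supp\sigma$. Let $V=2(\mu-|J|)>0$. Choose a smooth proper $\rho\ge0$ with $|\nabla\rho|\le1$ and $\rho=0$ on $K$, having $1$ as a regular value. Fix a smooth $\zeta:\R\to[0,1]$ with $\zeta=0$ on $(-\infty,2]$ and $\zeta=1$ on $[3,\infty)$. For small $\eps>0$ such that $4/\eps$ is a regular value, set
$$h=\frac{\zeta(\rho)}{\eps^{-1}-\rho/4}\quad\text{on }\{\rho<4/\eps\}.$$
With $A=\{2\le\rho\le3\}$ and a constant $C$ independent of $\eps$,
\begin{equation}\label{hineq}
2|\nabla h|-h^2\le C\eps\,\mathbf 1_A.
\end{equation}
Let $\hat h=h-\psi(\rho)$, where $\psi\ge0$ is smooth on $(1,\infty)$, vanishes on $[2,\infty)$ and tends to $\infty$ at $1$. Theorem \ref{bubble} gives a minimiser $E$ in $\{1\le\rho\le4/\eps\}$. Let $\Omega$ be the component of $\{\rho\le1\}\cup\overline E$ containing $K$. It is a compact smooth domain, and on its boundary $\rho>1$ and $H\ge-h$.

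\medskip

We first prove a trace inequality. Let $\varphi\ge0$ be smooth on $\Omega$ and vanish where $\rho\le2$. Compare $E$ with the set obtained by removing $\{x\in\Omega:\varphi>t\}$. For almost every $t>0$, minimality gives
$$|\p\Omega\cap\{\varphi>t\}|+\int_{\{\varphi>t\}}h\le|\{\varphi=t\}|.$$
Integrating in $t$, we get $\int_{\p\Omega}\varphi+\int_\Omega h\varphi\le\int_\Omega|\nabla\varphi|$. Take $\varphi=h\phi^2$ and use \eqref{hineq}:
\begin{equation}\label{trace}
\begin{split}
2\int_{\p\Omega}h\phi^2&\le\int_\Omega2|\nabla h|\phi^2+4h|\phi||\nabla\phi|-2h^2\phi^2\\
&\le4\int_\Omega|\nabla\phi|^2+C\eps\int_{\Omega\cap A}\phi^2.
\end{split}
\end{equation}
Write $\|\phi\|^2=\int_\Omega a|\nabla\phi|^2+V\phi^2$. Since $V$ has a positive minimum on $A$, for small $\eps$ this implies
\begin{equation}\label{trace2}
2\int_{\p\Omega}h\phi^2\le\frac4a\|\phi\|^2,\qquad2\int_{\p\Omega}h\le C\eps|A|.
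\end{equation}

\medskip

As $4/a<1$, for $\delta>0$ the Robin problem
$$-a\Delta v+Vv=0\ \text{ in }\Omega,\qquad a\p_\nu v-2hv=2h+\delta\ \text{ on }\p\Omega$$
is coercive and has a smooth solution. Testing with the negative part of $v$ shows that $v\ge0$. Testing with $v$, and using \eqref{trace2} and the Cauchy--Schwarz inequality, we get
$$\left(1-\frac4a\right)\|v\|^2\le\int_{\p\Omega}(2h+\delta)v\le\left(\sqrt{C\eps|A|}+C_\Omega\delta\right)\|v\|.$$
Here $C_\Omega$ comes from the ordinary trace inequality. We choose $\delta$ with $C_\Omega\delta\le\eps$, so that $\|v\|\to0$ as $\eps\to0$. The set $\Omega\cap\{\rho<1\}$ is a union of components of the fixed set $\{\rho<1\}$. Hence interior estimates show that the $C^2$ norm of $v$ on $\Omega\cap\{\rho\le\frac12\}$ tends to $0$.

Let $u=1+\zeta(6\rho)v$. Then $u\ge1$, and $u=1$ near $K$. The quantity $-a\Delta u+Vu$ equals $V$ where $\rho\ge\frac12$, and equals $V+o(1)$ where $\rho\le\frac12$. So for small $\eps$, the data with seed $(g,\sigma)$ and factor $u$ satisfy, by \eqref{confcmc},
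$$2u^p(\tilde\mu-|\tilde J|_{\tilde g})\ge-a\Delta u+Vu>0.$$
On $\p\Omega$,
$$2u^{\frac n{n-2}}\tilde H=2Hu+a\p_\nu u=2(H+h)u+\delta>0.$$
Near $\p\Omega$ we have $\tilde k=\frac\tau n\tilde g$, and for such data the strict DEC reads $R>s$. Apply Theorem \ref{double}, keeping the second fundamental form equal to $\frac\tau n$ times the metric near $\p\Omega$. The double is the required initial data set.
\end{proof}

It remains to remove the small amount of matter that Proposition \ref{umbilic} placed on the given piece. The estimate must not depend on the closed manifold, over which we have no control.

\begin{proof}[Proof of Theorem \ref{cmc}]
Let $K$ be compact. Take a bounded smooth connected domain $U\supset K$ on which $c\not\equiv0$. Take a smooth $\eta$ with $0\le\eta\le1$ which vanishes near $K$, with $1-\eta\in C_c^\infty(U)$. By Propositions \ref{umbilic} and \ref{closing}, there are closed data $(X_j,g_j,k_j)$ with mean curvature $\tau$, satisfying the strict DEC, such that $\overline U\subset X_j$, $J_j=0$ on $\overline U$, and $(g_j,k_j)\to(g,k)$ in $C^\infty(\overline U)$. Extend $\eta$ by $1$ to $X_j$. On $X_j$ we solve
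\begin{equation}\label{lich}
a\Delta_ju=F_j(u):=2\mu_j\left(u-\eta^2u^{-\frac n{n-2}}\right)+|\sigma_j|^2(u-u^{-p-2})+|s|(u^p-u).
\end{equation}
The constant $1$ is a supersolution. With $c_j=|\sigma_j|^2+|s|$, we have
\begin{equation}\label{Fbound}
F_j(u)\le2\mu_j(1-\eta^2)-\frac\kappa2c_j(1-u)\quad\text{for }\tfrac12\le u\le1.
\end{equation}

To construct a subsolution, solve $-a\Delta_g\psi_0=c$ and $-a\Delta_g\psi_1=1$ in $U$ with zero boundary values. By the Hopf lemma, $\psi_0-t_1\psi_1>0$ in $U$ for small $t_1>0$. For small $t_0\in(0,\frac\kappa4)$, the function $\psi=t_0(\psi_0-t_1\psi_1)$ satisfies $0\le\psi\le\frac12$ and $a\Delta_g\psi+\frac\kappa4c\ge t_0t_1$. So for large $j$,
$$a\Delta_j\psi+\frac\kappa4c_j\ge\frac{t_0t_1}2\quad\text{on }\overline U.$$
Extend $\psi$ by zero. This adds a non-negative measure on $\p U$ to its Laplacian. Set
$$\theta_j=\frac4{t_0t_1}\sup_U\mu_j\to0,\qquad u_-=1-\theta_j(1-\psi).$$
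By \eqref{Fbound}, we have $F_j(u_-)\le2\mu_j-\frac\kappa4\theta_jc_j\le a\Delta_ju_-$ in $U$, and $F_j(u_-)\le0$ outside $U$. Thus $u_-$ is a weak subsolution, and \eqref{lich} has a smooth solution with $1-\theta_j\le u_j\le1$. By interior estimates, $u_j\to1$ in $C^\infty_{loc}(U)$.

By \eqref{confcmc}, the data with seed $(g_j,\sigma_j)$ and factor $u_j$ have
$$\tilde\mu=\eta^2u_j^{-p-\frac n{n-2}}\mu_j,\qquad|\tilde J|_{\tilde g}=u_j^{-p-\frac n{n-2}}|J_j|_{g_j}.$$
Moreover $\tilde J=\eta^2\tilde J$, as $J_j=0$ on $U$. So Theorem \ref{density} applies to these data. Since it preserves the mean curvature, a diagonal argument completes the proof.
\end{proof}

\section{Isometric embeddings and asymptotically flat data}\label{embed}

\begin{proof}[Proof of Corollary \ref{exact}]
Let $K$ be compact. Take a bounded smooth domain $U\supset K$ such that no open subset of $M\setminus U$ carries a KID, and let $\overline A$ be a closed outer collar of $\p U$. By Theorem \ref{main}, there are closed vacuum data $(X_j,g_j,k_j)$ containing $\overline U\cup\overline A$, which converge smoothly to $(g,k)$ on this set. Use $(g,k)$ on $U$ and $(g_j,k_j)$ on $X_j\setminus(\overline U\cup A)$, and interpolate on $A$ by a fixed cut-off function. The resulting densities are supported in a fixed compact subset of $A$. Theorem \ref{local} with $\varphi_j=0$, applied on each component of $A$, gives closed vacuum data which equal $(g,k)$ on $U$.

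If $S$ is a compact subset of the development, the union of its causal past and its causal future meets $M$ in a compact set $K$. So $S$ lies in the domain of dependence of the corresponding $U$. By uniqueness for the Cauchy problem, this domain embeds in the maximal development of the closed data.
\end{proof}

\begin{proof}[Proof of Corollary \ref{AF}]
By Theorem \ref{cmc}, it suffices to treat closed maximal vacuum data $(X^3,g,\sigma)$ with $R_g=|\sigma|^2\not\equiv0$, and to approximate them on compact subsets of $X\setminus\{x\}$ for a given point $x$. Let $G>0$ be the Green function of $-8\Delta+R_g$ with pole $x$. The equation
$$-8\Delta w+R_gw=|\sigma|^2(\eps G+w)^{-7}$$
on $X$ has the supersolution $1$ and the weak subsolution $\max\{1-\eps G,0\}$. For $w\ge0$ its right-hand side is bounded and Lipschitz in both the point and $w$, so there is a solution $w\in C^{2,\alpha}(X)$ between them.

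The function $u=\eps G+w$ is smooth away from $x$, and $1\le u\le1+\eps G$. By \eqref{conf}, the data $(u^4g,u^{-2}\sigma)$ on $X\setminus\{x\}$ are maximal and vacuum. As usual, they are asymptotically flat in inverted normal coordinates at $x$. Finally, $u\to1$ in $C^\infty_{loc}(X\setminus\{x\})$ as $\eps\to0$.
\end{proof}

\appendix
\section{Proof of Theorem \ref{density}}\label{app}

We identify vector fields with $1$-forms by $g$, and write
$$\CK W=\mathcal L_Wg-\tfrac2n(\dv W)g.$$
The unknowns are a function $v$, with $u=1+v$, a vector field $W$, and a parameter $t\in\R^m$. For a family $(\mu_t,J_t)$ equal to $(\mu,J)$ at $t=0$, define
\begin{equation}\label{limit}
\Psi(v,W,t)=\begin{pmatrix}-a\Delta u+(R_g-\mu_t)u-\left(|\sigma+\CK W|^2+\mu_t\right)u^{-p-2}-su^p\\[2pt]\dv(\sigma+\CK W)-J_t-\frac{n-1}nu^{p+1}d\tau\end{pmatrix}.
\end{equation}
Then $\Psi(0)=0$. We will see that $\Psi$ is a weak limit of the vacuum constraint operators \eqref{conf}. Fix $r>n$.

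\begin{prop}\label{onto}
There is a smooth family $(\mu_t,J_t)=\eta^2(\bar\mu_t,\bar J_t)$, with $(\bar\mu_0,\bar J_0)=(\bar\mu,\bar J)$, for which $D\Psi(0):W^{2,r}\times\R^m\to L^r$ is surjective.
\end{prop}

\begin{proof}
The linearisation in $(v,W)$ has the form
$$P(v,W)=\left(-a\Delta v+c_1v-2\langle\sigma,\CK W\rangle,\ \dv\CK W-c_2v\,d\tau\right),$$
with a smooth function $c_1$ and a constant $c_2$. It is elliptic. Its range is the annihilator of the finite dimensional space of smooth solutions $(N,Y)$ of
$$a\Delta N=c_1N-c_2Y(\tau),\qquad\dv\CK Y=-4\dv(N\sigma).$$
Differentiate the first equation, take the divergence of the second, and use
\begin{align*}
\dv\CK Y&=\Delta Y+\tfrac{n-2}n\nabla\dv Y+\operatorname{Ric}(Y),\\
\dv\dv\CK Y&=\tfrac{2(n-1)}n\Delta\dv Y+2\dv(\operatorname{Ric}(Y)).
\end{align*}
We find that $Z=(N,\nabla N,Y,\dv Y)$ satisfies $|\Delta Z|\le C(|Z|+|\nabla Z|)$. By Aronszajn's unique continuation theorem \cite{A}, a solution which vanishes on $\{\eta\ne0\}$ is zero.

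Let $(N_i,Y_i)$, $1\le i\le m$, be a basis of solutions, and set
$$(\bar\mu_t,\bar J_t)=(\bar\mu,\bar J)+\sum_it_i\left(\tfrac12N_i,Y_i\right).$$
Then $\p_{t_i}\Psi(0)=-\eta^2(N_i,Y_i)$. The matrix $\int_X\eta^2(N_iN_l+\langle Y_i,Y_l\rangle)$ is positive definite, so these vectors span a complement to the range of $P$.
\end{proof}

Next we write the matter as a finite sum of null dusts.

\begin{prop}\label{dust}
There are finitely many functions $\phi_A$, compact sets $K_A$, and symmetric tensors $b_A$ supported in $K_A$, smooth in $(x,t)$ for small $t$, such that
\begin{enumerate}
\item $d\phi_A\ne0$ on $K_A$, and $|d\phi_A|\ne|d\phi_B|$ on $K_A\cap K_B$ for $A\ne B$,
\item $\tr_gb_A=0$, $b_A(\nabla\phi_A,\cdot)=0$, and $b_A=0$ where $\eta=0$,
\item $(\mu_t,J_t)=\frac18\sum_A|b_A|^2|d\phi_A|\,\left(|d\phi_A|,d\phi_A\right)$.
\end{enumerate}
\end{prop}

\begin{proof}
At a point $x$, the future timelike vector $(\bar\mu,\bar J)$ is a combination, with positive coefficients, of null vectors $(1,\nu_A)$ which span $\R\oplus T_x^*X$. Indeed, after a Lorentz transformation $\bar J=0$, and we can take $\nu_A=\pm e^i$. Choose $\phi_A$ with $d\phi_A(x)=\nu_A$. The vectors $(1,d\phi_A/|d\phi_A|)$ still span near $x$. So near $(x,0)$ there are smooth positive functions $\alpha_A$ with
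$$(\bar\mu_t,\bar J_t)=\sum_A\alpha_A\left(1,d\phi_A/|d\phi_A|\right).$$
As $n\ge3$, near $x$ there are orthonormal $1$-forms $e^1,e^2$ orthogonal to $d\phi_A$. Let $T_A=(e^1\otimes e^1-e^2\otimes e^2)/\sqrt2$.

Cover $X$ by finitely many such neighbourhoods, and take subordinate smooth functions $\xi$ whose squares sum to $1$. For each neighbourhood and each of its indices, set
$$b_A=\sqrt{8\alpha_A}\,\eta\,\xi\,|d\phi_A|^{-1}T_A,\qquad K_A=\supp\xi.$$
Then (2) and (3) hold. They continue to hold if each $\phi_A$ is multiplied by a positive constant, and choosing these constants successively large gives (1).
\end{proof}

For large $\lambda$, let
$$e=\frac1\lambda\sum_Ab_A\sin(\lambda\phi_A),\qquad\beta=\frac12\sum_A|d\phi_A|\,b_A\cos(\lambda\phi_A).$$
Let $\gamma=g+e$, and let $\omega$ be the $\gamma$-trace-free part of $S=\sigma+\CK W+\beta$. Denote by $\Psi_\lambda(v,W,t)$ the pair of right-hand sides in \eqref{conf} for the seed $(\gamma,\omega)$ and the factor $u$. A zero of $\Psi_\lambda$ gives vacuum data with mean curvature $\tau$. Write
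$$z=(v,W,t),\qquad|z|_1=\|(v,W)\|_{C^1}+|t|.$$

We call an expression \emph{oscillatory} if it is a finite sum of terms $Q\cos(\lambda\psi)$ and $Q\sin(\lambda\psi)$ of the following kind. The coefficient $Q$ is a smooth function of $(x,t,v,\nabla v,W,\nabla W)$, independent of $\lambda$, and it vanishes for $x$ outside a compact set on which $d\psi\ne0$. The phases that occur are $\phi_A$, $\phi_A+\phi_B$, and $\phi_A-\phi_B$ with $A\ne B$. They have no critical points on the relevant supports, by Proposition \ref{dust}(1).

\begin{prop}\label{expansion}
Uniformly for small $|z|_1$, the difference $\Psi_\lambda(z)-\Psi(z)$ is an oscillatory expression plus a remainder bounded pointwise by
$$C\lambda^{-1}\left(1+|\nabla^2v|+|\nabla^2W|\right).$$
\end{prop}

\begin{proof}
Write $\simeq$ for equality up to such terms. All derivatives are taken with respect to $g$. We have $\nabla^le=O(\lambda^{l-1})$. By Proposition \ref{dust}(2), $\tr_ge=0$ and
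$$\dv e=\frac1\lambda\sum_A(\dv b_A)\sin(\lambda\phi_A).$$
In the second order expansion of scalar curvature, the quadratic terms involving $\tr_ge$, $\dv e$ or the curvature of $g$ are therefore $O(\lambda^{-1})$. So are the terms of higher order, and
$$R_\gamma=R_g+\dv\dv e+\langle e,\Delta e\rangle+\tfrac34|\nabla e|^2-\tfrac12\nabla_le_{ij}\nabla^ie^{lj}+O(\lambda^{-1}).$$
Here $\dv\dv e\simeq0$, and products of waves with different indices are $\simeq0$. For equal indices, the last quadratic term vanishes to leading order, as $b_A(\nabla\phi_A,\cdot)=0$. Thus
$$R_\gamma\simeq R_g+\sum_A|b_A|^2|d\phi_A|^2\left(\tfrac34\cos^2(\lambda\phi_A)-\sin^2(\lambda\phi_A)\right)\simeq R_g-\mu_t.$$
The contracted difference of the connections of $\gamma$ and $g$ is $\dv e-\frac12d\tr_ge+O(\lambda^{-1})$, which is $O(\lambda^{-1})$. So $\Delta_\gamma u\simeq\Delta u$. Also
$$|\omega|_\gamma^2\simeq|S|^2\simeq|\sigma+\CK W|^2+\mu_t.$$
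This proves the assertion for the first component.

For the second component, raise the indices of $\omega$ with $\gamma$. Then
$$(\dv_\gamma\omega)_i=\nabla_j\omega^j_i+\tfrac12\omega^j_i\gamma^{lq}\nabla_je_{lq}-\tfrac12\omega^{jl}\nabla_ie_{jl}.$$
The middle term is $O(\lambda^{-1})$, as $\tr_ge=0$. In the first term, $\omega^j_i-g^{jl}S_{li}$ consists of contractions of $e\otimes S$ and of terms at least quadratic in $e$. The former are $\lambda^{-1}$ times an oscillatory expression, so their derivatives are $\simeq0$. The derivatives of the latter are remainders. Moreover $\dv\beta$ is oscillatory, by Proposition \ref{dust}(2). Hence the first term is $\simeq\dv(\sigma+\CK W)_i$. The last term is
$$\simeq-\tfrac12\langle\beta,\nabla_ie\rangle\simeq-\tfrac14\sum_A|b_A|^2|d\phi_A|\,\nabla_i\phi_A\cos^2(\lambda\phi_A)\simeq-(J_t)_i.$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{density}]
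Let $D=D\Psi(0)$. It is Fredholm and surjective, so it has a bounded right inverse $\mathcal B$. Since $r>n$, the operator $\mathcal B$ is compact from $L^r$ to the norm $|\cdot|_1$. We look for a fixed point of
$$T_\lambda f=f-\Psi_\lambda(z)=\left(Dz-\Psi(z)\right)+\left(\Psi(z)-\Psi_\lambda(z)\right),\qquad z=\mathcal Bf.$$
Let $C_1$ bound the $L^r$ norm of the oscillatory expression in Proposition \ref{expansion}, for all $\lambda$ and all small $|z|_1$. For small $\delta>0$, set
$$\mathcal K=\{f\in L^r:\ \|f\|_{L^r}\le C_1+2,\ |\mathcal Bf|_1\le\delta\}.$$
This set is convex, and it is compact and metrisable in the weak topology. The operator $\Psi_\lambda$ is affine in the second derivatives of $(v,W)$, which appear with coefficients depending only on $(x,t)$. Hence $T_\lambda$ is weakly continuous on $\mathcal K$.

We claim that $T_\lambda\mathcal K\subset\mathcal K$ if $\delta$ is small and $\lambda$ is large depending on $\delta$. The second order part of $\Psi$ is linear, so $\|Dz-\Psi(z)\|_{L^r}\le C\delta^2$ on $\mathcal K$. With Proposition \ref{expansion},
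$$\|T_\lambda f\|_{L^r}\le C\delta^2+C_1+C\lambda^{-1}\le C_1+2.$$
Next, let $f_j\in\mathcal K$ and $\lambda_j\to\infty$. After passing to a subsequence, $z_j=\mathcal Bf_j$ converges in $|\cdot|_1$, so the coefficients $Q$ of the oscillatory terms converge uniformly. By the Riemann--Lebesgue lemma, $\Psi(z_j)-\Psi_{\lambda_j}(z_j)\to0$ weakly in $L^r$. Its image under $\mathcal B$ then tends to $0$ in $|\cdot|_1$. As the sequence was arbitrary,
$$\sup_{f\in\mathcal K}|\mathcal BT_\lambda f|_1\le C\delta^2+o(1)\quad\text{as }\lambda\to\infty,$$
and the claim follows.

By the Schauder--Tychonoff theorem, $T_\lambda$ has a fixed point. Thus $\Psi_\lambda(z)=0$ for some $z$ with $|z|_1\le\delta$. For this value of $t$ and large $\lambda$, the equation is a semilinear elliptic system with smooth coefficients, so $(v,W)$ is smooth.

Take $\delta_j\to0$ and corresponding $\lambda_j\to\infty$. The resulting vacuum data satisfy (1) and (2). In the interior of $\{\eta=0\}$ we have $e=\beta=0$. There the system does not depend on $\lambda$ or $t$, and $(v,W)=0$ solves it. As $(v_j,W_j)\to0$ in $C^1$, interior estimates give (3).
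\end{proof}

\begin{thebibliography}{99}

\bibitem{A} N. Aronszajn, {\em A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. \textbf{36} (1957), 235--249.

\bibitem{BH} C. B\"ar and B. Hanke, {\em Boundary conditions for scalar curvature}, Perspectives in Scalar Curvature, Vol. 2, World Scientific (2023); arXiv:2012.09127.

\bibitem{BCS} R. Beig, P. T. Chru\'sciel and R. Schoen, {\em KIDs are non-generic}, Ann. Henri Poincar\'e \textbf{6} (2005), 155--194.

\bibitem{B} G. A. Burnett, {\em The high-frequency limit in general relativity}, J. Math. Phys. \textbf{30} (1989), 90--96.

\bibitem{CLZ} S. Cecchini, M. Lesourd and R. Zeidler, {\em Positive mass theorems for spin initial data sets with arbitrary ends and dominant energy shields}, Int. Math. Res. Not. (2024), no. 9, 7870--7890.

\bibitem{Ch} S. Chen, {\em Uniformly positive scalar curvature on manifold interiors}, arXiv:2610.07608 (2026).

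\bibitem{CL} O. Chodosh and C. Li, {\em Generalized soap bubbles and the topology of manifolds with positive scalar curvature}, Ann. of Math. \textbf{199} (2024), 707--740.

\bibitem{CC} P. T. Chru\'sciel and W. Cong, {\em Gluing variations}, arXiv:2302.06928 (2023).

\bibitem{CD} P. T. Chru\'sciel and E. Delay, {\em On mapping properties of the general relativistic constraints operator in weighted function spaces, with applications}, M\'em. Soc. Math. Fr. \textbf{94} (2003).

\bibitem{CIP} P. T. Chru\'sciel, J. Isenberg and D. Pollack, {\em Initial data engineering}, Comm. Math. Phys. \textbf{257} (2005), 29--42.

\bibitem{CH} J. Corvino and L.-H. Huang, {\em Localized deformation for initial data sets with the dominant energy condition}, Calc. Var. Partial Differential Equations \textbf{59} (2020); arXiv:1606.03078.

\bibitem{CS} J. Corvino and R. Schoen, {\em On the asymptotics for the vacuum Einstein constraint equations}, J. Differential Geom. \textbf{73} (2006), 185--217.

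\bibitem{Cz} S. Czimek, {\em An extension procedure for the constraint equations}, Ann. PDE \textbf{4} (2018); arXiv:1609.08814.

\bibitem{DFP} B. Devyver, M. Fraas and Y. Pinchover, {\em Optimal Hardy weight for second-order elliptic operator: an answer to a problem of Agmon}, J. Funct. Anal. \textbf{266} (2014), 4422--4489.

\bibitem{G} M. Gromov, {\em Four lectures on scalar curvature}, Perspectives in Scalar Curvature, Vol. 1, World Scientific (2023).

\bibitem{LLU} D. A. Lee, M. Lesourd and R. Unger, {\em Density and positive mass theorems for incomplete manifolds}, Calc. Var. Partial Differential Equations \textbf{62} (2023), 194.

\bibitem{LUY} M. Lesourd, R. Unger and S.-T. Yau, {\em The positive mass theorem with arbitrary ends}, arXiv:2103.02744 (2021).

\bibitem{R} H. Ringstr\"om, {\em On the Topology and Future Stability of the Universe}, Oxford University Press (2013).

\bibitem{T1} A. Touati, {\em High-frequency solutions to the constraint equations}, arXiv:2206.13062 (2022).

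\bibitem{T2} A. Touati, {\em The reverse Burnett conjecture for null dusts}, arXiv:2402.17530 (2024).

\bibitem{Ts} T.-Y. Tsang, {\em Positive mass theorem for initial data sets with arbitrary ends}, arXiv:2604.26978 (2026).

\bibitem{Z} J. Zhu, {\em Width estimate and doubly warped product}, Trans. Amer. Math. Soc. \textbf{374} (2021), 1497--1511.

\end{thebibliography}
\end{document}
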